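# Excluding a star and a planar induced minor bounds the tree-independence number: a short proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chudnovsky, Czyżewska, Pilipczuk and Rzążewski proved that $K_{1,s}$-free graphs excluding a fixed planar induced minor have polylogarithmic tree-independence number. We give a short proof whose only inputs, beyond textbook facts, are Ramsey's theorem and the ordinary Grid Minor Theorem. The proof gives a constant bound, and so also settles the conjecture of Dallard, Krnc, Kwon, Milanič, Munaro, Štorgel and Wiederrecht.

## 1. Introduction

Graphs are finite and simple. A graph is *$K_{1,s}$-free* if it has no induced subgraph isomorphic to $K_{1,s}$. An *induced minor* of $G$ is a graph obtained from $G$ by deleting vertices and contracting edges. For $X\subseteq V(G)$, let $\alpha(X)$ be the largest size of an independent subset of $X$. The *tree-independence number* $\text{tree-}\alpha(G)$ is the least $k$ such that $G$ has a tree decomposition in which every bag $X$ satisfies $\alpha(X)\le k$.

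### Previous results

Dallard et al. [10] conjectured that, for every $s$ and every planar graph $H$, the $K_{1,s}$-free graphs with no $H$ induced minor have bounded tree-independence number. Known cases include those where $H$ is a wheel [5] or an apex-forest [13]. See also [3] for outerstring graphs.

The best general bound we know of is due to Chudnovsky, Czyżewska, Pilipczuk and Rzążewski [6]: every such graph on $n\ge2$ vertices satisfies
$$\text{tree-}\alpha(G)\le(\log_2 n)^{c_{s,H}}.\tag{$*$}$$
Their argument is a brief deduction from three substantial results:

- a structure theorem of Chudnovsky, Hajebi and Spirkl on complete bipartite induced minors [8];
- a polynomial treewidth bound of Hajebi [11];
- a theorem of Chudnovsky, E S and Lokshtanov [7] that converts treewidth bounds into polylogarithmic bounds on tree-independence number, using containers, linear programming and random sampling.

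The first two can now be replaced by a theorem of Hickingbotham, Illingworth, Micek and Walczak [12, Theorem 1.6], which bounds treewidth polynomially in the maximum degree. That route rests on their bound on asymptotic dimension, and still needs [7].

### What is new

We use none of these results, and we prove the conjecture itself.

**Theorem 1.** *For every integer $s\ge1$ and every planar graph $H$ there is an integer $K$ such that every $K_{1,s}$-free graph $G$ with no $H$ induced minor satisfies $\text{tree-}\alpha(G)\le K$.*

This implies $(*)$. For $n\ge3$, choose $c_{s,H}$ with $(\log_2 3)^{c_{s,H}}\ge K$. For $n=2$, both sides of $(*)$ equal $1$.

The main new step is the following colouring result, in which $H$ need not be planar. A *monochromatic component* of a vertex colouring is the vertex set of a component of the subgraph induced by one colour class.

**Proposition 2.** *For every integer $s\ge1$ and every graph $H$ there is an integer $\kappa$ such that every $K_{1,s}$-free graph with no $H$ induced minor has a vertex colouring with at most $\kappa$ colours in which every monochromatic component $P$ satisfies $\alpha(P)\le\kappa$.*

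The colouring is built greedily. To deduce Theorem 1, we contract the monochromatic components and show that the resulting graph has bounded treewidth. We do not optimise the constants, which are very large.

### Credit for ideas

Repeatedly removing a tree of shortest paths is a standard technique for minor-free graphs; see Andreae [2] and Abraham et al. [1]. We remove the closed neighbourhood of the tree. Our key addition is to choose the tree so that its attachment vertices in earlier parts lose all their neighbours in the current component.

Lemma 4 is Korhonen's contraction–uncontraction technique [14], which Bonnet, Hodor, Korhonen and Masařík [4] combined with clustered edge-colourings. Hickingbotham and Joret [13] also use $K_{1,s}$-freeness to reduce to graphs of bounded degree. The bounded-degree case, Lemma 5, is Korhonen's theorem [14]. We include a short version of his argument, so it is not used as a black box.

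## 2. Preliminaries

A vertex set is *connected* if it is non-empty and induces a connected subgraph. Two sets are *anticomplete* if they are disjoint and no edge joins them. We write $N(\cdot)$ and $N[\cdot]$ for open and closed neighbourhoods, and $\operatorname{tw}$ for treewidth. In a $K_{1,s}$-free graph, $\alpha(N[v])\le s$ for every $v$, and no vertex has neighbours in each of $s$ pairwise anticomplete sets.

Let $\mathcal P$ be a partition of $V(G)$ into connected sets, and let $G/\mathcal P$ be obtained by contracting each part to a vertex. Replacing each bag of a tree decomposition of $G/\mathcal P$ by the union of its parts gives a tree decomposition of $G$. Hence
$$\operatorname{tw}(G/\mathcal P)<k\quad\Longrightarrow\quad
\text{tree-}\alpha(G)\le k\max_{P\in\mathcal P}\alpha(P)
\ \text{ and }\ 
\operatorname{tw}(G)<k\max_{P\in\mathcal P}|P|.\tag{1}$$

We use two classical theorems.

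**Ramsey's theorem** [15]. *For all $r,t,m$ there is $M$ such that, whenever the $r$-subsets of an $M$-element set are coloured with $t$ colours, some $m$-element subset has all its $r$-subsets of one colour.*

**Grid Minor Theorem** [16]. *For every planar graph $W$ there is an integer $g(W)$ such that every graph of treewidth at least $g(W)$ has $W$ as a minor.*

We also use three textbook facts. Taking minors does not increase treewidth. If $W$ has maximum degree at most $3$, then every graph with a $W$ minor contains a subdivision of $W$ as a subgraph. Walls (hexagonal grids) are planar graphs with all degrees $2$ or $3$; they have unbounded treewidth, and every planar graph is a minor of some wall.

Finally, short chords do not destroy an induced minor.

**Lemma 3.** *Let $S$ be a subgraph of $F$, and suppose that $S$ is obtained from a graph $J$ by subdividing every edge at least twice. If the ends of every edge of $F[V(S)]$ are at distance at most $2$ in $S$, then $J$ is an induced minor of $F$.*

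*Proof.* On the path of $S$ replacing each edge of $J$, choose an edge joining two subdividing vertices. Deleting the chosen edges splits $S$ into components $B_v$, one for each $v\in V(J)$. A chosen edge joins $B_u$ to $B_v$ exactly when $uv\in E(J)$.

The chosen edges form a matching, so a path of length at most $2$ in $S$ uses at most one of them. Thus $F$ has no edge between $B_u$ and $B_v$ when $u,v$ are distinct and non-adjacent in $J$. Contracting each $B_v$ in $F[V(S)]$ gives $J$. ∎

## 3. Proof of Proposition 2

Let $G$ be $K_{1,s}$-free with no $H$ induced minor.

### The construction

We partition $V(G)$ into sets $X_1,X_2,\dots$. Suppose that $X_1,\dots,X_{i-1}$ have been defined and do not cover $V(G)$. Let $C_i$ be the vertex set of a component of $G-(X_1\cup\dots\cup X_{i-1})$, and put
$$A_i=\{j<i:\text{ some vertex of }X_j\text{ has a neighbour in }C_i\}.$$

- For each $j\in A_i$, choose a vertex $y_{j,i}\in X_j$ with a neighbour in $C_i$. Let $Z_{j,i}$ be a maximal independent subset of $N(y_{j,i})\cap C_i$. Then $1\le|Z_{j,i}|<s$.
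- Choose $r_i\in C_i$, and join it to each vertex of each $Z_{j,i}$ by a shortest path in $G[C_i]$. Let $T_i$ be the connected set consisting of $r_i$ and the vertices of these paths.
- Put $X_i=N[T_i]\cap C_i$.

By the maximality of $Z_{j,i}$, every neighbour of $y_{j,i}$ in $C_i$ lies in $N[Z_{j,i}]$, and hence in $X_i$. Therefore
$$\text{no vertex of }T_i\cup\{y_{j,i}:j\in A_i\}\text{ has a neighbour in }C_i\setminus X_i.\tag{2}$$

If $j\in A_i$, then $C_i$ is connected, avoids $X_1,\dots,X_j$, and has a neighbour in $C_j$. So $C_i\subseteq C_j\setminus X_j$. In particular, if $a<b$ both lie in $A_i$, then $X_a$ has a neighbour in $C_i\subseteq C_b$. It follows that
$$a\in A_b\quad\text{and}\quad C_b\subseteq C_a\setminus X_a\qquad\text{for all }a<b\text{ in }A_i.\tag{3}$$

### The sets $A_i$ are small

**Claim.** *There is $M=M(s,H)$ such that $|A_i|<M$ for every $i$.*

*Proof.* Fix $i$. All indices $a,b,c,d$ below belong to $A_i$.

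By (2) and (3), the sets $T_a$ are pairwise anticomplete, and $y_{a,b}$ is defined whenever $a<b$. This vertex has a neighbour in $Z_{a,b}\subseteq T_b$, so it is not in $T_a$. As it belongs to $X_a$, it has a neighbour in $T_a$ and lies in none of the sets $T_c$. Moreover, (2) and (3) give the following.

- **(a)** If $c<a<b$, then $y_{a,b}$ has no neighbour in $T_c$, since $y_{a,b}\in C_a\subseteq C_c\setminus X_c$.
- **(b)** If $a<b<c$, then $y_{a,b}$ has no neighbour in $C_c$, since $C_c\subseteq C_b\setminus X_b$. In particular, it has no neighbour in $T_c$, and it is not adjacent to $y_{c,d}$ for any $d>c$.

Let $m=\max\{2s+2,\ |V(H)|+|E(H)|\}$, and consider three statements:

- **(i)** $y_{a,c}$ has a neighbour in $T_b$, where $a<b<c$;
- **(ii)** $y_{a,d}$ is adjacent to $y_{b,c}$, where $a<b<c<d$;
- **(iii)** $y_{a,c}$ is adjacent to $y_{b,d}$, where $a<b<c<d$.

Suppose that $|A_i|\ge M$, where $M$ is sufficiently large in terms of $m$. Apply Ramsey's theorem to triples and then to quadruples. This gives $m$ indices in $A_i$ on which each of the three statements is either always true or always false. Rename these indices $1,\dots,m$, preserving their order.

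Each statement must be always false, because otherwise $G$ contains an induced $K_{1,s}$:

- If (i) is always true, then $y_{1,s+2}$ has a neighbour in each of $T_2,\dots,T_{s+1}$.
- If (ii) is always true, then $y_{1,2s+2}$ is adjacent to $y_{2k,2k+1}$ for $k=1,\dots,s$. These vertices are pairwise non-adjacent by (b).
- If (iii) is always true, then $y_{1,s+2}$ is adjacent to $y_{s+2-k,\,s+2+k}$ for $k=1,\dots,s$. These vertices are pairwise non-adjacent because (ii) is always false.

In the last two cases the $s$ listed neighbours are distinct, since they lie in different sets $X_a$.

Thus, among $T_1,\dots,T_m$, the vertex $y_{a,b}$ has neighbours in exactly $T_a$ and $T_b$. In particular, the vertices $y_{a,b}$ are all distinct. Two of them can be adjacent only if they share an index: two disjoint pairs of indices are separated, nested or crossing, and these cases are excluded by (b) and the failure of (ii) and (iii).

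Let $H'$ be obtained from $H$ by subdividing every edge once. By the choice of $m$, we may assume that $V(H')\subseteq\{1,\dots,m\}$. Keep the sets $T_a$ with $a\in V(H')$ and the vertices $y_{a,b}$ with $ab\in E(H')$ and $a<b$. Delete all other vertices of $G$, and contract each $T_a$.

The resulting induced minor $F$ has a spanning subgraph $S$ that is $H'$ with every edge subdivided once, that is, $H$ with every edge subdivided three times. Every other edge of $F$ joins two $y$-vertices sharing an index, and these are at distance $2$ in $S$. By Lemma 3, $H$ is an induced minor of $F$, and hence of $G$. This contradiction proves the claim. ∎

### The colouring

By the claim, we can choose $\varphi(1),\varphi(2),\ldots\in\{1,\dots,M\}$ greedily so that $\varphi(i)\ne\varphi(j)$ for all $j\in A_i$. Distinct sets $X_i,X_j$ with $\varphi(i)=\varphi(j)$ are then anticomplete. Let $d_i$ denote distance from $r_i$ in $G[C_i]$, and give each $v\in X_i$ the colour
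$$\bigl(\varphi(i),\ d_i(v)\bmod 2\bigr).$$
This uses at most $2M$ colours.

A monochromatic component $P$ lies in a single $X_i$. Since $d_i$ changes by at most $1$ along an edge, it takes a single value $\ell$ on $P$. Every vertex of $P$ therefore lies in $N[t]$ for some $t\in T_i$ with $|d_i(t)-\ell|\le1$. The set $T_i$ is a union of at most $sM$ shortest paths starting at $r_i$, so there are at most $3sM$ such vertices $t$. Hence $\alpha(P)\le3s^2M$, and Proposition 2 holds with $\kappa=3s^2M$. ∎

## 4. Contraction and uncontraction

**Lemma 4.** *For every $k$ there is an integer $f(k)$ with the following property. Let $\mathcal P$ be a partition of $V(G)$ into connected sets with $\operatorname{tw}(G/\mathcal P)\ge f(k)$. Then we can mark at most three vertices in each part so that*
$$\operatorname{tw}\Bigl(G\Bigl[\bigcup_{P\in\mathcal P}P'\Bigr]\Bigr)\ge k$$
*whenever each $P'$ is a connected subset of $P$ containing the marked vertices of $P$.*

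*Proof.* Take a wall $W$ of treewidth at least $k$, and put $f(k)=g(W)$. Then $G/\mathcal P$ contains a subdivision of $W$. For each edge $PQ$ of this subdivision, choose an edge of $G$ between $P$ and $Q$, and mark its ends. Each part receives at most three marks. For any sets $P'$ as in the statement, $G[\bigcup P']$ has $W$ as a minor. ∎

**Lemma 5** (Korhonen [14]). *For every $\Delta$ and every planar graph $H$ there is $k$ such that every graph with maximum degree at most $\Delta$ and no $H$ induced minor has treewidth less than $k$.*

*Proof.* Let $D$ be the six-vertex tree with two adjacent vertices of degree $3$ and four leaves. Call a set of six vertices *bad* if it spans a copy of $D$, not necessarily induced.

In a graph of maximum degree at most $\Delta$, the number of bad sets meeting a given bad set is bounded in terms of $\Delta$. So the bad sets can be split greedily into a bounded number of *packings*, meaning families of pairwise disjoint sets. It therefore suffices to prove the following by induction on $q$.

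> There is $k_q$ such that $\operatorname{tw}(G)<k_q$ whenever $G$ has no $H$ induced minor and its bad sets can be split into $q$ packings, possibly empty.

First let $q=0$, so there are no bad sets. Take a wall with an $H$ minor, and subdivide every edge once to obtain $J$. Then $H$ is an induced minor of $J$, since deleting an edge of the wall can be simulated by deleting its subdividing vertex. Let $W$ be $J$ with every edge subdivided twice, and put $k_0=g(W)$.

If $\operatorname{tw}(G)\ge k_0$, then $G$ contains a subdivision $S$ of $W$, which has minimum degree $2$. Suppose an edge of $G$ joins vertices $u,v\in V(S)$ at distance at least $3$ in $S$. Then $u$, $v$ and two $S$-neighbours of each are six distinct vertices forming a bad set. So there is no such edge. By Lemma 3, $J$ is an induced minor of $G$, and hence so is $H$, a contradiction.

Now let $q\ge1$, put $k_q=6f(k_{q-1})$, and suppose that $\operatorname{tw}(G)\ge k_q$. Let $\mathcal P$ consist of the sets of the last packing, together with all other vertices as singletons. By (1), $\operatorname{tw}(G/\mathcal P)\ge f(k_{q-1})$. Mark vertices as in Lemma 4.

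Each set of the last packing spans a copy of $D$, which has four leaves and at most three marks. Delete one unmarked leaf from each such set; the rest of the set stays connected. By Lemma 4, the remaining induced subgraph has treewidth at least $k_{q-1}$. All its bad sets belong to the first $q-1$ packings, contrary to the induction hypothesis. ∎

## 5. Proof of Theorem 1

Take $\kappa$ from Proposition 2, and take $k$ from Lemma 5 with $\Delta=4s\kappa^2$. Colour $G$ as in Proposition 2, and let $\mathcal P$ be the partition into monochromatic components. We claim that $\operatorname{tw}(G/\mathcal P)<f(k)$.

Suppose not, and mark vertices as in Lemma 4. For each $P\in\mathcal P$, a shortest path in $G[P]$ is induced, so it has at most $2\alpha(P)\le2\kappa$ vertices. Two such paths suffice to connect the marked vertices of $P$. Hence these vertices lie in a connected set $P'\subseteq P$ with $|P'|\le4\kappa$. By Lemma 4, the graph $G'=G[\bigcup P']$ has treewidth at least $k$.

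Distinct parts of the same colour are anticomplete, so each vertex has neighbours in fewer than $s$ parts of each colour. The maximum degree of $G'$ is therefore at most $s\cdot\kappa\cdot4\kappa=\Delta$. Since $G'$ has no $H$ induced minor, this contradicts Lemma 5.

Thus $\operatorname{tw}(G/\mathcal P)<f(k)$, and (1) gives $\text{tree-}\alpha(G)\le\kappa f(k)$. This bound depends only on $s$ and $H$. ∎
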